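\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}
\setlist[enumerate]{label=\textbf{\arabic*.}, leftmargin=0.8cm}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\w}{\omega}
\newcommand{\pd}{\partial}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\PD}{\operatorname{PD}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}

\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
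\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[Infinitely Many Closed Characteristics]{Infinitely Many Closed Characteristics\\ on Virtually Stable 3-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a virtually contact, or more generally virtually stable, Hamiltonian structure on a closed irreducible 3-manifold has infinitely many closed characteristics unless the manifold is a graph manifold. On a hyperbolic 3-manifold, we also show that the closed characteristics span the first homology. Both conclusions hold for every volume-preserving flow on a hyperbolic 3-manifold which is $C^0$-close to a Reeb flow.
\end{abstract}

\maketitle
{\setcounter{tocdepth}{2}\tableofcontents}

\section{Introduction}

\subsection{Results on the number of closed characteristics}
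Let $Y$ be a closed connected oriented 3-manifold. A \emph{Hamiltonian structure} on $Y$ is a nowhere vanishing closed 2-form $\w$. Its kernel is an oriented line field, whose closed leaves are the \emph{closed characteristics} of $\w$. Equivalently, these are the simple periodic orbits of the volume-preserving vector field $V$ defined by $i_V\mathrm{vol}=\w$.

When $\w$ is the differential of a contact form, closed characteristics exist by Taubes' proof of the Weinstein conjecture \cite{Tau07}, and there are either two or infinitely many of them. This dichotomy was proved for non-degenerate forms in \cite{CDR} and for torsion first Chern class in \cite{CGHHL}; the general case appears in the recent preprints \cite{Two,Bir}. Less is known outside the contact setting. Recall that $\w$ is \emph{stable} if there is a 1-form $\theta$ with $\theta\wedge\w>0$ and $d\theta=h\w$ for some function $h$. Hutchings--Taubes \cite{HT} found one closed characteristic for stable structures on manifolds other than torus bundles, Cardona \cite{Car} extended this to steady Euler flows, and Cardona--Rechtman \cite{CR} studied multiplicity for non-degenerate stable structures. Some hypothesis is needed, since every $Y$ carries a smooth Hamiltonian structure with only finitely many closed characteristics \cite{Kup}.

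We study structures for which the contact or stabilizing form exists only on the universal cover $\widetilde Y$. Boundedness on $\widetilde Y$ always refers to a metric lifted from $Y$.

\begin{definition}\label{def:vs}
A Hamiltonian structure $\w$ is \emph{virtually stable} if there are a bounded 1-form $\alpha$ on $\widetilde Y$, a bounded function $h$ on $\widetilde Y$, and a constant $c>0$ so that
\[d\alpha=h\w\qquad\text{and}\qquad|\alpha(v)|\geq c|v|\quad\text{for all }v\in\ker\w.\]
It is \emph{virtually contact} if one can take $h=1$.
\end{definition}

Virtually contact structures were introduced by Cieliebak--Frauenfelder--Paternain \cite{CFP} in their study of magnetic flows, and further examples are built in \cite{WZ}. They need not be exact or stable, and their cohomology class may be irrational. Paternain asked whether they have closed characteristics (see \cite[\S1]{BWZ}). Bae--Wiegand--Zehmisch \cite{BWZ} found one when $\alpha$ is $C^3$-bounded and either $\ker\alpha$ is overtwisted or $\pi_2(Y)\neq0$. We know of no general multiplicity result. One difficulty is that $\alpha$ does not descend to $Y$, so the closed orbits carry no evident action filtration. We prove that closed characteristics are infinite in number on most irreducible 3-manifolds.

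\begin{maintheorem}\label{thm:inf}
Let $Y$ be a closed oriented irreducible 3-manifold which is not a graph manifold. Then every virtually stable Hamiltonian structure on $Y$ has infinitely many closed characteristics. Moreover, there are non-contractible closed characteristics $\gamma_1,\gamma_2,\ldots$ so that $\gamma_i^a$ and $\gamma_j^b$ are not freely homotopic for any $i\neq j$ and any non-zero integers $a,b$.
\end{maintheorem}

No non-degeneracy assumption is made. We count Seifert manifolds and torus bundles as graph manifolds, so the topological hypothesis says that the geometric decomposition of $Y$ has a hyperbolic piece. It cannot be dropped, as irrational ellipsoids and linear flows on $T^3$ show. One consequence of our results is that on a hyperbolic manifold, the abundance of Reeb orbits survives perturbations with arbitrary flux.

\begin{corollary}\label{cor:robust}
Let $\beta$ be a contact form on a closed hyperbolic 3-manifold $Y$. Then every smooth vector field which preserves $\beta\wedge d\beta$ and is sufficiently $C^0$-close to the Reeb vector field has infinitely many simple periodic orbits, and their classes span $H_1(Y;\R)$.
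\end{corollary}

Such perturbations need not be stable, and on other 3-manifolds they can destroy every periodic orbit; see Example \ref{ex:two}. Our argument does not reach graph manifolds or reducible manifolds. For virtually contact structures we expect the following.

\begin{conjecture}
A virtually contact structure on a closed connected oriented 3-manifold has either two or infinitely many closed characteristics.
\end{conjecture}

\subsection{Results on homology classes and near-symplectic completions}
Theorem \ref{thm:inf} is obtained by applying the following homological statement to finite covers of $Y$.

\begin{maintheorem}\label{thm:hom}
Let $Y$ be as in Theorem \ref{thm:inf} and let $\w$ be a virtually stable Hamiltonian structure on $Y$. If $\phi\in H^1(Y;\Z)$ has non-zero Thurston norm, then $\phi(\gamma)\neq0$ for some closed characteristic $\gamma$. In particular, if $Y$ is hyperbolic, the closed characteristics span $H_1(Y;\R)$.
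\end{maintheorem}

For a contact-type hypersurface in a closed symplectic 4-manifold, Chen \cite{Che} produced closed characteristics by stretching the neck along the hypersurface and following Taubes' holomorphic curves. Closed curves are stretched along aperiodic stable hypersurfaces in \cite[\S3.2]{Bei}, and along general hypersurfaces in \cite{FH,Pra}. We use the same scheme, which meets two obstacles in our setting.

First, $(Y,\w)$ need not embed in any closed symplectic 4-manifold. We get around this by letting the symplectic form vanish along circles away from $Y$.

\begin{maintheorem}\label{thm:comp}
Let $Z$ be a closed connected oriented 4-manifold and $S\subset Z$ a compact submanifold of codimension zero. Let $\Omega$ be a positively oriented symplectic form on a neighbourhood of $S$ whose class lies in the image of $H^2(Z;\R)\to H^2(S;\R)$. Suppose $Z\setminus S$ contains a closed connected oriented surface of positive self-intersection. Then, after taking finitely many connected sums of $Z$ with itself away from $S$, the form $\Omega|_S$ extends to a near-symplectic form, all of whose zero circles are untwisted, on the resulting manifold $X\cong Z\#k(S^1\times S^3)$.
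\end{maintheorem}

No convexity is required of $\pd S$. The summands $S^1\times S^3$ do not destroy Seiberg--Witten invariants, so the near-symplectic version of Taubes' $SW=\mathrm{Gr}$ theorem, due to Gerig \cite{Ger20,Ger22}, supplies curves crossing $Y$.

Second, without a stabilizing form on $Y$, the slices of these curves could lengthen exponentially along the neck. We rule this out by averaging $\alpha$ over abelian subgroups of $\pi_1(Y)$. This controls the length wherever the curve is topologically simple, and a genus bound limits the number of places where it is not.

\subsection*{Outline}
Section \ref{sec:rec} fixes conventions and states the results we quote. Section \ref{sec:proofs} proves Theorem \ref{thm:comp}, then Theorem \ref{thm:hom}, and finally Theorem \ref{thm:inf} and Corollary \ref{cor:robust}.

\section{A recollection on curves and covers}\label{sec:rec}

\subsection{Some conventions}\label{sec:conv}
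Let $\w$ be a Hamiltonian structure on $Y$. Choose a 1-form $\lambda$ with $\lambda\wedge\w>0$ and set $\w_t=\w+t\,d\lambda$. Replacing $\lambda$ by a small multiple, we assume $\lambda\wedge\w_t>0$ for $|t|\leq4$. Write $S_a=[-a,a]_t\times Y$. Then
\[\Omega=\w+d(t\lambda)=dt\wedge\lambda+\w_t\]
is symplectic on $S_4$. Let $R_t$ be the vector field on $Y$ with $i_{R_t}\w_t=0$ and $\lambda(R_t)=1$. The closed characteristics of $\w$ are the simple periodic orbits of $R_0$.

As $\lambda$ is scaled down, the line fields $\ker\w_t$ converge uniformly to $\ker\w$. So if $\w$ is virtually stable, we may shrink $\lambda$ and multiply $\alpha$ by a non-zero constant to arrange that
\begin{equation}\label{eq:alpha}
\alpha(R_t)\geq1\quad\text{on }\widetilde Y\text{ for all }|t|\leq4.
\end{equation}

Fix a complex structure $j$ on $\xi=\ker\lambda$ compatible with $\w|_\xi$. For each integer $N\geq1$, choose a smooth function $f_N>0$ with $f_N(t)=|t|$ whenever $|t|\geq e^{-N}$, and define an almost-complex structure on $S_4$ by
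\[J_N\big(f_N(t)\pd_t\big)=R_t,\qquad J_N|_\xi=j.\]
Each $J_N$ is $\Omega$-compatible, because $\xi$ and $\mathrm{span}(\pd_t,R_t)$ are $\Omega$-orthogonal. The structures $J_N$ all agree outside $S_1$.

If $u:\Sigma\to S_4$ is a map from an oriented surface and $t_0$ is a regular value of $t\circ u$, we call $u^{-1}(\{t_0\}\times Y)$ a \emph{regular slice}. We orient it as the boundary of $\{t\circ u\leq t_0\}$ and regard it as a collection of loops in $Y$. The \emph{genus} of a disconnected surface is the sum of the genera of its components.

\subsection{Near-symplectic forms and holomorphic curves}
A closed 2-form $\Omega$ on an oriented 4-manifold $X$ is \emph{near-symplectic} if at each point either $\Omega\wedge\Omega>0$, or $\Omega=0$ and $\nabla\Omega$ has rank three. A closed self-dual form which is transverse to the zero section of $\Lambda^+$ is near-symplectic. When $X$ is closed, the zero set is a union of circles, each of which is \emph{twisted} or \emph{untwisted}. Twisted circles can be eliminated by Luttinger's moves, which create and reconnect circles inside small neighbourhoods of points and arcs; see \cite[\S1, in particular Rmk.~1.9]{Per}.

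Away from the zero set, $\Omega$ determines a spin$^c$-structure $\s_\Omega$, and any spin$^c$-structure $\s$ on $X$ restricts there to $\s_\Omega\otimes L_\s$ for a line bundle $L_\s$. Let $d(\s)$ denote the expected dimension of the Seiberg--Witten moduli space. We need the following consequence of Gerig's work.

\begin{theorem}[{\cite[\S\S1.3--1.4]{Ger22}, \cite[Props.~3.13 and 3.16]{Ger20}}]\label{thm:gerig}
Let $(X,\Omega)$ be a closed connected near-symplectic 4-manifold with $b_2^+>1$ and only untwisted zero circles. Let $\s$ be a spin$^c$-structure with $d(\s)=k$ so that $SW_{X,\s}(\eta_1\wedge\cdots\wedge\eta_k)$ is odd for some $\eta_1,\ldots,\eta_k\in H_1(X;\Z)$. Assume that $L_\s$ has degree at least $-1$ on each embedded symplectic sphere of square $-1$.

Then the zero set has an arbitrarily small open tubular neighbourhood whose complement $X_0$ has concave boundary with a non-degenerate contact form $\lambda_0$, and the following holds. Let $\widehat X_0$ be the completion of $X_0$ by the end $((-\infty,0]_r\times\pd X_0,d(e^r\lambda_0))$, and fix a suitable cylindrical almost-complex structure on this end. For a generic compatible extension $J$ over $X_0$, there is a finite sum $\cC=\sum m_iC_i$ of irreducible $J$-holomorphic curves in $\widehat X_0$, with positive integer multiplicities and with ends at Reeb orbits, so that:
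\begin{enumerate}
\item $\cC$ represents $A_\s=\PD(c_1(L_\s))\in H_2(X_0,\pd X_0;\Z)$;
\item the Fredholm indices $\ind(C_i)$ add up to $k$, and $m_i=1$ unless $\ind(C_i)=0$.
\end{enumerate}
\end{theorem}

To verify the hypotheses, we use three properties of the Seiberg--Witten invariants of manifolds with $b_2^+>1$. Here $U$ denotes the point class.

\begin{proposition}\label{prop:SW}
\leavevmode
\begin{enumerate}[itemsep=0.2cm]
\item (Symplectic manifolds \cite{Tau94,Tau00}) If $Z$ is symplectic, its canonical spin$^c$-structure and the conjugate of that structure have $d=0$ and invariant $\pm1$. Also $SW_{Z,\s}(U^m)=0$ for all $\s$ and all $m>0$.
\item (One-handles \cite[Prop.~2.2]{OSadj}) Let $X=Z\#k(S^1\times S^3)$, let $\eta_1,\ldots,\eta_k$ be the new circles, and identify spin$^c$-structures on $X$ and $Z$. Then
\[SW_{X,\s}(U^m\eta_1\wedge\cdots\wedge\eta_k)=\pm SW_{Z,\s}(U^m).\]
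\item (Blow-ups \cite[Thm.~2.2]{OSThom}) Let $X=X'\#\overline{\C P^2}$, and let $\s$ be a spin$^c$-structure on $X$ with $d(\s)\geq0$ which induces $\s'$ on $X'$. Then $SW_{X,\s}(a)=\pm SW_{X',\s'}(U^ma)$, where $2m=d(\s')-d(\s)$.
\end{enumerate}
\end{proposition}

Finally, we pass from generic to prescribed almost-complex structures by Fish's target-local compactness theorem.

\begin{theorem}[{\cite[Thm.~A]{Fis}}]\label{thm:fish}
Let $W$ be a compact manifold with boundary, with almost-Hermitian structures $(J^n,g^n)$ converging smoothly to $(J,g)$. Consider compact $J^n$-holomorphic curves in $W$, without constant components, with boundary on $\pd W$ and with uniformly bounded area and genus. After passing to a subsequence and discarding the parts in an arbitrarily thin collar of $\pd W$, these curves Gromov converge to a nodal $J$-holomorphic curve.
\end{theorem}

\subsection{Finite covers of 3-manifolds}
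Write $\|\phi\|$ for the Thurston norm of a class $\phi\in H^1(Y;\R)$. An integral class has norm zero exactly when its Poincar\'e dual is represented by embedded spheres and tori. In a closed hyperbolic 3-manifold every map from a sphere or torus is null-homologous, since up to homotopy it factors through a circle. Hence the norm is non-degenerate there.

\begin{proposition}\label{prop:3mfd}
Let $Y$ be a closed oriented irreducible 3-manifold which is not a graph manifold.
\begin{enumerate}[itemsep=0.2cm]
\item (Fibred cones \cite{Thu}) If $Y$ fibres over the circle and $e$ is the Euler class of the tangent planes to the fibres, then $\|\phi\|=|\phi(\PD(e))|$ on the closure of the corresponding fibred cone.
\item (Covers \cite[Cor.~6.13]{Gab}) For a finite cover $p$, one has $\|p^*\phi\|=\deg(p)\|\phi\|$.
\item (Virtual fibring \cite{Ago08,Ago13,Wis,PW}) For every non-zero $\phi\in H^1(Y;\Z)$, there is a finite cover $p$ so that $p^*\phi$ lies in the closure of a fibred cone.
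\item (Largeness \cite{Ago13}) If $Y$ is hyperbolic, then $\pi_1(Y)$ is \emph{large}, meaning that a finite index subgroup surjects onto a non-abelian free group.
\item (Virtual domination \cite{Sun}) For every closed connected oriented 3-manifold $M$, some finite cover of $Y$ admits a degree one map to $M$.
\end{enumerate}
\end{proposition}

The hypotheses on $Y$, and virtual stability of $\w$, pass to connected finite covers.

\section{Proofs of the main theorems}\label{sec:proofs}

\subsection{Dipoles, inflation, and near-symplectic completions}
In this section we prove Theorem \ref{thm:comp}. The first step is a Runge-type argument, which approximates $\Omega$ by a closed self-dual form with finitely many poles. After inversion, each pole looks like the end of the standard $\R^4$. We then glue these ends into large Darboux balls near the surface of positive square.

\begin{proof}[Proof of Theorem \ref{thm:comp}]
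Let $B\subset Z\setminus S$ be the given surface. Choose an area form $\sigma$ on $B$ of total area $B\cdot B$, and a connection form $\theta$ on the normal circle bundle, with period one on the fibres and $d\theta=-\sigma$. Let $x$ be the area coordinate on the normal discs, and identify $\nu=\{x\leq\frac12\}$ with a tubular neighbourhood of $B$ in $Z\setminus S$. Whenever $H(x)>0$ and $H'(x)<0$, the form
\begin{equation}\label{eq:tube}
-d(H\theta)=H\sigma-H'\,dx\wedge\theta
\end{equation}
extends smoothly across $B$ and is symplectic on $\nu$.

There is a closed 2-form $\Omega_0$ on $Z$ which equals $\Omega$ near $S$ and equals \eqref{eq:tube}, with $H=1-x$, near $\nu$. To find it, start from any closed extension of $\Omega$, adjust its integral over $B$ by a multiple of a Thom form of $B$, and then add an exact form supported near $\nu$. Let $K\neq Z$ be a compact neighbourhood of $S\cup\nu$, with smooth boundary, on which $\Omega_0$ is symplectic. Let $O$ be the union of one open ball from each component of $Z\setminus K$. Choose a metric which is flat on $O$ and makes $\Omega_0$ self-dual near $K$. The anti-self-dual part $f$ of $\Omega_0$ is then supported in $Z\setminus K$.

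On anti-self-dual forms, $\Delta=d^-d^*$ is half the Hodge Laplacian. Let $\cH$ be its kernel, $G$ its Green operator, and $P=d^*G$. Thus $d^-P\mu=\mu$ for every distribution $\mu$ orthogonal to $\cH$. Let $\cD$ be the span of the Dirac sections $v\delta_p$ with $p\in O$ and $v\in\Lambda^-_p$. Call $\mu\in\cD$ \emph{balanced} if $\mu-f$ is orthogonal to $\cH$. Balanced elements exist, because by unique continuation no non-zero element of $\cH$ vanishes on $O$. For balanced $\mu$, the form
\[\Omega_\mu=\Omega_0+dP(\mu-f)\]
is smooth, closed, and self-dual on $Z\setminus\supp\mu$.

\smallskip
\emph{Step 1: the form $P(\mu-f)$ can be made arbitrarily $C^1$-small on $K$.} If not, the Hahn--Banach theorem gives a distributional 1-form $T$ supported in $K$ so that $\langle T,P(\mu-f)\rangle=1$ for all balanced $\mu$. Put $\psi=Gd^-T$, so that $\langle\psi,\mu-f\rangle=1$ for all such $\mu$. Since $d^-T$ is orthogonal to $\cH$, we have $\Delta\psi=d^-T$, and so $\psi$ is smooth and harmonic on $Z\setminus K$. Taking differences, $\psi$ annihilates every element of $\cD$ which is orthogonal to $\cH$. As $\cH$ is finite-dimensional, $\psi$ agrees on $O$ with some $\psi_0\in\cH$. By unique continuation, $\psi=\psi_0$ on $Z\setminus K$. But then $\langle\psi,\mu-f\rangle=\langle\psi_0,\mu-f\rangle=0$, a contradiction.

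\smallskip
\emph{Step 2: the shape of a pole.} Take flat coordinates $z$ centred at $p\in O$, let $y=\iota(z)=z/|z|^2$ be the inversion, and regard $v\in\Lambda_p^-$ as a constant form. Writing $i_z$ and $i_y$ for contraction with the radial vector fields,
\[d^*(|z|^{-2}v)=2|z|^{-4}i_zv=2\iota^*(i_yv),\qquad\text{so}\qquad dd^*(|z|^{-2}v)=4\iota^*v.\]
Consequently, if $\mu$ has coefficient $v$ at $p$, then near $p$
\begin{equation}\label{eq:pole}
\Omega_\mu=c_0\,\iota^*v+(\text{a smooth closed form}),
\end{equation}
where $c_0\neq0$ is universal. The same expansion holds for $dP\mu$ when $\mu\in\cD$ is orthogonal to $\cH$. Note that $v\mapsto(\iota^*v)(z)$ is $|z|^{-4}$ times an isometry $\Lambda^-\to\Lambda^+$.

\smallskip
\emph{Step 3: transversality.} We first claim that for any $q\in Z$, the values $(dP\mu)(q)$ span $\Lambda_q^+$ as $\mu$ ranges over the elements of $\cD$ orthogonal to $\cH$ with $q\notin\supp\mu$. Suppose they are all orthogonal to some non-zero $w\in\Lambda^+_q$. Applying the reasoning of Step 1 to $T=d^*(w\delta_q)$, we find that $\psi-\psi_0$ is supported at $q$ and satisfies $\Delta(\psi-\psi_0)=d^-d^*(w\delta_q)$. Comparing orders gives $\psi-\psi_0=v\delta_q$ for some $v$. Comparing principal symbols then shows that $(\zeta\wedge i_\zeta w)^-$ is independent of the unit covector $\zeta$. This is impossible, because that expression has norm $|w|/2$ and has mean zero over the unit sphere. The claim follows.

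For a finite set $\cP\subset O$, let $V(\cP)$ be the space of $\mu\in\cD$ which are supported in $\cP$ and orthogonal to $\cH$. Let $\mu_0$ be given by Step 1. Take $\cP$ to contain $\supp\mu_0$, together with two disjoint finite sets to each of which $\cH$ restricts injectively. Then the coefficient at any one point of $\cP$ can be prescribed freely within $V(\cP)$, and this remains true when $\cP$ is enlarged. By Step 2, the evaluation map $V(\cP)\to\Lambda^+_q$ is onto for all $q$ in a punctured neighbourhood of $\cP$. By the claim and compactness of the rest of $Z$, we can enlarge $\cP$ so that it is onto for all $q\notin\cP$. Sard's theorem now gives $\mu\in\mu_0+V(\cP)$, arbitrarily close to $\mu_0$, with non-zero coefficient at every point of $\cP$ and with $\Omega_\mu$ transverse to zero on $Z\setminus\cP$.

\smallskip
\emph{Step 4: gluing.} Let $\rho$ be a cutoff function supported in $K$ and equal to one near $S\cup\nu$, chosen in advance of Step 1. Replace $\Omega_\mu$ by $\Omega_\mu-d(\rho P(\mu-f))$. By Step 1, the new form is symplectic on $K$, and it equals $\Omega_0$ near $S\cup\nu$.

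Near $p\in\cP$, write the smooth term in \eqref{eq:pole} as $d\beta$ with $\beta(p)=0$, and cut $\beta$ off so that it vanishes on a tiny ball about $p$. The resulting error is bounded independently of the size of the ball, while $\iota^*v$ grows like $|z|^{-4}$, so the form stays symplectic near $p$. A punctured neighbourhood of $p$ is now symplectomorphic to $\{|y|>a\}\subset(\R^4,c_0v)$ for some $a$.

Next, change the function $H$ in \eqref{eq:tube} so that it is still positive with negative derivative, equals $1-x$ near $x=\frac12$, and equals a large multiple of $1-x$ for $x\leq\frac14$. When the multiple is large enough, $\nu$ contains disjoint symplectic copies of the balls $\{|y|\leq a+2\}\subset(\R^4,c_0v)$, one for each $p\in\cP$. Remove $\{|y|\leq a+1\}$ from each copy, remove $\{|y|\geq a+2\}\cup\{p\}$ at the corresponding pole, and identify the two shells $\{a+1<|y|<a+2\}$. Each identification is an oriented connected sum of $Z$ with itself, and the forms glue to a near-symplectic form on the resulting manifold $X$. Finally, eliminate any twisted circles by Luttinger's moves, performed in $X\setminus S$.
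\end{proof}

\subsection{Lefschetz fibrations and curves of bounded genus}
Throughout this section, $Y$ fibres over the circle with connected fibre $F$ of genus $g\geq2$, and $e\in H^2(Y;\Z)$ is the Euler class of the tangent planes to the fibres. The Hamiltonian structure $\w$ is arbitrary and bears no relation to the fibration. We begin with a standard smooth embedding of $Y$; compare \cite{KM}.

\begin{lemma}\label{lem:embed}
There is a smooth embedding of $Y$ in a closed symplectic 4-manifold $Z$ with $b_2^+(Z)>1$ so that $c_1(TZ)|_Y=e$, the map $H^2(Z;\R)\to H^2(Y;\R)$ is onto, and $Z\setminus Y$ contains a closed connected oriented surface of positive self-intersection.
\end{lemma}

\begin{proof}
Every mapping class of $F$ is a product of right-handed Dehn twists. Factoring the monodromy of $Y$ and its inverse in this way gives a Lefschetz fibration over $S^2$ whose restriction to the equator is $Y$.

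Consider the double cover of $\C P^2$ branched along a smooth curve of degree $2g+2$. After two blow-ups, a generic pencil of lines makes it a genus $g$ Lefschetz fibration with a section. It is simply connected and has $b_2^+=g(g-1)+1\geq3$. Hence its vanishing cycles span $H_1(F)$, and the complement of a fibre has $b_2^+\geq2$. Take the fibre sum of our fibration with one copy of this surface on each side of the equator, and call the result $Z=W_+\cup_YW_-$.

By \cite[Thm.~10.2.18]{GS}, $Z$ has a symplectic form for which the fibres are symplectic. The symplectic complement of the fibres is trivial over $Y$, so $c_1(TZ)|_Y=e$. Since $b_2^+(W_+)\geq2$, we get both $b_2^+(Z)>1$ and the required surface. Lastly $H^3(W_\pm,Y)\cong H_1(W_\pm)=0$, so each class in $H^2(Y;\R)$ extends over both $W_+$ and $W_-$, and hence over $Z$.
\end{proof}

We use the notation of Section \ref{sec:conv} in the next definition.

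\begin{definition}\label{def:persist}
A class $\Gamma\in H_1(Y;\Z)$ is \emph{persistent} if there is $E>0$ with the following property. For every $N\geq1$, there are a compact Riemann surface $\Sigma$, possibly disconnected or empty, and a $J_N$-holomorphic map $u:\Sigma\to S_3$ so that:
\begin{enumerate}
\item $u(\pd\Sigma)$ is disjoint from $S_2$;
\item the genus of $\Sigma$ and the area $\int_\Sigma u^*\Omega$ are at most $E$;
\item the regular slices with $|t|\leq2$ represent $\Gamma$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:curves}
The class $\PD(e)$ is the difference of two persistent classes.
\end{proposition}

\begin{proof}
Take $Z$ from Lemma \ref{lem:embed} and identify $S_4$ with a tubular neighbourhood of $Y$, respecting orientations. Theorem \ref{thm:comp}, applied to $S=S_3$, gives a near-symplectic form on $X\cong Z\#k(S^1\times S^3)$, which we again call $\Omega$. Let $\s_+$ and $\s_-$ be the spin$^c$-structures on $X$ coming from the canonical spin$^c$-structure of $Z$ and its conjugate. They differ by $c_1(TZ)$. Hence the classes $\Gamma_\pm\in H_1(Y;\Z)$, obtained by intersecting $A_{\s_\pm}$ with $\{t\}\times Y$, satisfy $\Gamma_+-\Gamma_-=\pm\PD(e)$. We show that both are persistent. Let $\s$ be either of $\s_\pm$.

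\smallskip
\emph{Step 1: existence of curves.} Put $a=\eta_1\wedge\cdots\wedge\eta_k$. By Proposition \ref{prop:SW}, $d(\s)=k$ and $SW_{X,\s}(a)=\pm1$. Suppose $L_\s$ had degree at most $-2$ on a symplectic sphere of square $-1$. Then $c_1(\s)$ would have degree at most $-3$ on it. Let $\s_1$ agree with $\s$ away from the sphere and have Chern number $-1$ on it. Two applications of the blow-up formula give $SW_{X,\s_1}(U^ma)=\pm1$ with $m>0$. Then $SW_{Z,\s_1}(U^m)\neq0$, which is impossible as $Z$ is symplectic. So Theorem \ref{thm:gerig} applies, and we may assume $S_3$ lies in the interior of $X_0$.

Extend the structures $J_N$ from $S_3$ over $\widehat X_0$, using the same extension for all $N$. Let $J$ be a generic structure which is $C^\infty$-close to $J_N$ and equal to it on the end, and let $\cC=\sum m_iC_i$ be given by Theorem \ref{thm:gerig}. Below, ``bounded'' means bounded independently of $N$, $J$, and $\cC$.

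\smallskip
\emph{Step 2: area.} Let $\rho(r)$ equal one for $r\leq-1$ and vanish near $r=0$. Then $\Omega-d(\rho e^r\lambda_0)$ is closed and compactly supported on $\widehat X_0$, and by Stokes' theorem $d(\rho e^r\lambda_0)$ integrates to zero over $\cC$. So $E_0=\int_\cC\Omega$ depends only on $A_\s$. Again by Stokes' theorem, $E_0$ bounds the integral of $\lambda_0$ over each slice of $\cC$ in the end, the integral of $d\lambda_0$ over the part of $\cC$ in the end, and the total action of the asymptotic orbits. Only finitely many Reeb orbits have action at most $E_0$. Let $\mathcal U\subset\pd X_0$ be a tubular neighbourhood of them, and let $\tau$ be a trivialization of $\ker\lambda_0$ over $\mathcal U$.

\smallskip
\emph{Step 3: the relative Chern number $c_\tau(\cC)$ is bounded.} Choose a connection on $\det T\widehat X_0$ which on the end is pulled back from $\pd X_0$ and is the trivial connection given by $\tau$ over $\mathcal U$. If $\kappa$ is its Chern form, then $c_\tau(\cC)=\int_\cC\kappa$. Since $H^2(X;\R)\to H^2(Y;\R)$ is onto and the zero set is one-dimensional, there is a closed 2-form $\kappa'$, supported in the interior of $X_0$, which equals $\kappa$ on $S_2$. The integral $\int_\cC\kappa'$ depends only on $A_\s$. On $X_0\setminus S_2$, the structure $J$ is close to a fixed one, so the integral of $\kappa-\kappa'$ over $\cC\cap X_0$ is at most a constant times $E_0$ in absolute value.

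It remains to bound the integral of $\kappa$ over the end. There, $\cC$ has bounded area for the cylindrical metric in each window $[r-1,r]\times\pd X_0$. By Taubes' compactness theorem for currents \cite[Prop.~3.3]{Tau98}, used as in \cite[\S9]{Hut02}, there is $\epsilon>0$ with the following property: if $r\leq-1$ and the integral of $d\lambda_0$ over the part of $\cC$ in $[r-2,r+1]\times\pd X_0$ is less than $\epsilon$, then the part of $\cC$ in $[r-1,r]\times\pd X_0$ lies over $\mathcal U$. Indeed, a limit of counterexamples would be a union of cylinders over Reeb orbits of action at most $E_0$. As $\kappa$ vanishes over $\mathcal U$, only a bounded number of windows contribute, and each contributes a bounded amount.

\smallskip
\emph{Step 4: genus.} The Fredholm index formula \cite[\S3.2]{Hut14} reads
\[\ind(C_i)=-\chi(C_i)+2c_\tau(C_i)-CZ_\tau(C_i),\]
where the last term is the sum of the Conley--Zehnder indices of the ends. By Step 2, $\sum m_iCZ_\tau(C_i)$ is bounded, and $\sum m_i\ind(C_i)=k$. Hence $-\sum m_i\chi(C_i)$ is bounded. A component contained in $S_2$ is closed, and it is not a sphere because $\pi_2(Y)=0$. It thus has $\chi\leq0$, and we discard it; this does not affect the homology class of the slices. No component lies entirely in the end, so each remaining component meets $X_0\setminus S_2$. By monotonicity, it has area bounded away from zero. So the number of remaining components, counted with multiplicity, is bounded, and therefore so is their total genus.

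\smallskip
\emph{Step 5: removing genericity.} Fix $N$ and take a sequence of generic structures converging to $J_N$. Choose $b\in(2,3)$ so that all the resulting curves are transverse to $\pd S_b$. Apply Theorem \ref{thm:fish} to their parts in $S_b$, taking $m_i$ disjoint copies of each remaining $C_i$. The normalization of the limit satisfies Definition \ref{def:persist}, with $E$ independent of $N$.
\end{proof}

\subsection{Neck-stretching, averaging, and closed characteristics}
This is the only section in which virtual stability enters. We need an elementary fact about surfaces.

\begin{lemma}\label{lem:surf}
Let $\Sigma$ be a compact oriented surface of genus $g$ with $b$ boundary circles. Let $Q_1,\ldots,Q_m$ be compact connected subsurfaces with disjoint interiors, so that each $\pi_1(Q_i)$ has non-abelian image in the fundamental group of its component of $\Sigma$. Then $m\leq2g+b$.
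\end{lemma}

\begin{proof}
Shrink the $Q_i$ so that they are disjoint and miss $\pd\Sigma$, and add to each $Q_i$ the components of its complement which are discs. Such a disc contains no other $Q_j$, so the subsurfaces remain disjoint. Each has non-abelian fundamental group and so has $\chi\leq-1$. The complement of their union now has no disc components. Hence a component of $\Sigma$ containing $n\geq1$ of the subsurfaces has $\chi\leq-n$. Summing over these components gives the bound.
\end{proof}

\begin{proposition}\label{prop:orbits}
If $\w$ is virtually stable, then every persistent class is a sum of homology classes of closed characteristics, with non-negative integer coefficients.
\end{proposition}

\begin{proof}
Let $\Gamma$ be persistent and let $u:\Sigma\to S_3$ be the $J_N$-holomorphic map of Definition \ref{def:persist}. Let $v:\Sigma\to Y$ be its projection. The letters $C$ and $K$ denote constants independent of $N$.

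On the region $e^{-N}\leq t\leq2$, we use the coordinate $s=\log t$, so that $J_N\pd_s=R_t$. For $w=a\pd_s+bR_t+\zeta$ with $\zeta\in\xi$, we have
\[(ds\wedge\lambda)(w,J_Nw)=a^2+b^2\qquad\text{and}\qquad\w_t(w,J_Nw)=\w_t(\zeta,j\zeta)=:|\zeta|^2.\]
Thus $u^*(ds\wedge\lambda)$ and $u^*\w_t$ are non-negative. Since $\Omega=t\,ds\wedge\lambda+\w_t$ and $\w=\w_t-t\,d\lambda$, we obtain the pointwise bounds
\begin{equation}\label{eq:pointwise}
|u^*d\lambda|\leq Cu^*(ds\wedge\lambda+\w_t)\qquad\text{and}\qquad|v^*\w|\leq Cu^*\Omega.
\end{equation}

Let $\gamma_s$ denote the slice at a regular value $s$. Because $u$ is holomorphic, $\lambda$ is positive along $\gamma_s$. Parametrize $\gamma_s$ so that its velocity is $R_t+\zeta$ with $\zeta\in\xi$, and set
\[L(s)=\int_{\gamma_s}\lambda,\qquad H(s)=\int_{\gamma_s}|\zeta|\,\lambda,\qquad D(s)=\int_{\gamma_s}|\zeta|^2\lambda.\]
The length of $\gamma_s$ in $Y$ is at most $C(L+H)$. The Cauchy--Schwarz inequality and the coarea formula give
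\begin{equation}\label{eq:coarea}
H\leq\sqrt{LD}\qquad\text{and}\qquad\int_{-N}^{\log2}\big(e^sL(s)+D(s)\big)\,ds\leq E.
\end{equation}
So for each $i=0,\ldots,N$, we can choose a regular value $s_i\in[-i,-i+\frac12]$ with $e^{s_i}L(s_i)+D(s_i)\leq3E$. Writing $L_i=L(s_i)$, we get
\begin{equation}\label{eq:good}
L_0\leq3E\qquad\text{and}\qquad H(s_i)\leq\sqrt{3EL_i}.
\end{equation}
Our main task is to bound all the $L_i$ independently of $N$.

\smallskip
\emph{Step 1: short intervals.} For regular values $s\in[-N,s_i]$, Stokes' theorem and \eqref{eq:pointwise} give $L(s)\leq L_i+CE+C\int_s^{s_i}L$. By Gr\"onwall's inequality,
\begin{equation}\label{eq:short}
L(s)+1\leq K(L_i+1)\qquad\text{whenever }0\leq s_i-s\leq2.
\end{equation}
This is the exponential area bound of Fish--Hofer \cite{FH} in its simplest form.

\smallskip
\emph{Step 2: abelian intervals.} For $i\leq j$, let $\Sigma_{ij}$ be the part of $\Sigma$ mapped to $\{s_j\leq s\leq s_i\}$. Call the pair $(i,j)$ \emph{abelian} if $v_*\pi_1(Q)\subset\pi_1(Y)$ is abelian for each component $Q$ of $\Sigma_{ij}$. We claim that, after increasing $K$,
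\begin{equation}\label{eq:abelian}
L_j+1\leq K(L_i+1)\qquad\text{for every abelian pair }(i,j).
\end{equation}
The point is that $K$ does not depend on $j-i$.

Suppose $i<j$, let $Q$ be a component of $\Sigma_{ij}$, and put $A=v_*\pi_1(Q)$. Let $\widehat Q\to Q$ be the cover corresponding to $\ker v_*$. It has deck group $A$, and $v$ lifts to an equivariant map $\hat v:\widehat Q\to\widetilde Y$. Being abelian, $A$ has a translation-invariant mean $\mathbf m$ on bounded functions. Triangulate $Q$ smoothly. For an oriented edge $\epsilon$ with lift $\hat\epsilon$, define
\[\bar\alpha(\epsilon)=\mathbf m\Big(g\mapsto\int_{g\hat\epsilon}\hat v^*\alpha\Big).\]
This makes sense because $\alpha$ is bounded, and it is independent of the lift because $\mathbf m$ is invariant. For a triangle $T$, apply Stokes' theorem to each lift of $T$ and take the mean. Since $d\alpha=h\w$ with $h$ bounded, \eqref{eq:pointwise} yields $|\bar\alpha(\pd T)|\leq C\int_Tu^*\Omega$. Summing over all triangles of all components,
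\[|\bar\alpha(\gamma_{s_i})-\bar\alpha(\gamma_{s_j})|\leq CE.\]
On the other hand, \eqref{eq:alpha} and the bound on $\alpha$ hold along every lift of every edge. Hence
\[\bar\alpha(\gamma_{s_j})\geq L_j-CH(s_j)\qquad\text{and}\qquad\bar\alpha(\gamma_{s_i})\leq C\big(L_i+H(s_i)\big).\]
By \eqref{eq:good}, we find $L_j-C\sqrt{L_j}\leq C(L_i+1)$, which implies \eqref{eq:abelian}.

\smallskip
\emph{Step 3: there are few non-abelian intervals.} On $[-2,-1]\times Y$, the structure $J_N$ is independent of $N$. So by the coarea formula, there is a regular slice at some $t_-\in[-2,-1]$ of length at most $C$. Let $\Sigma'$ be the part of $\Sigma$ mapped to $\{t_-\leq t\leq e^{s_0}\}$. By \eqref{eq:good}, the loops $v(\pd\Sigma')$ have total length at most $C$. Non-contractible loops in $Y$ have length bounded below, so at most $C$ of these loops are non-contractible. Cap off all the other boundary circles with discs and extend $v$ over the discs. The resulting surface has genus at most $E$ and at most $C$ boundary circles. By Lemma \ref{lem:surf}, there is $m_0$, independent of $N$, so that any sequence $i_0<i_1<\cdots<i_m$ in which no pair $(i_{n-1},i_n)$ is abelian has $m\leq m_0$.

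\smallskip
\emph{Step 4: the length bound.} Put $i_0=0$. Given $i_n$, let $i_{n+1}$ be the least index greater than $i_n$ for which $(i_n,i_{n+1})$ is not abelian, if there is one. By Step 3, this process stops after at most $m_0$ steps. The pair $(i_n,i_{n+1}-1)$ is abelian, so \eqref{eq:abelian} and \eqref{eq:short} give $L_{i_{n+1}}+1\leq K^2(L_{i_n}+1)$. Any index $j$ forms an abelian pair with the last $i_n$ not exceeding it. Therefore
\[L_j+1\leq K^{2m_0+1}(3E+1)\qquad\text{for }j=0,\ldots,N.\]
One more use of \eqref{eq:short} shows that $L(s)\leq C$ for all regular $s\in[-N,0]$.

\smallskip
\emph{Step 5: passing to the limit.} By \eqref{eq:coarea}, there is a regular value $\sigma_N\in[-N,-N/2]$ with $D(\sigma_N)\leq3E/N$. By Step 4, the slices $\gamma_{\sigma_N}$ have bounded length and $H(\sigma_N)\to0$ as $N\to\infty$. Discard their contractible components. What remains still represents $\Gamma$ and has a bounded number of components, which we may take to be constant along a subsequence.

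Each of these components is a loop with velocity $R_t+\zeta$, where $t=e^{\sigma_N}\to0$ and $\zeta\to0$ in $L^1$. Its period is bounded above by $L(\sigma_N)$. The period is also bounded below for large $N$, because the loop is non-contractible. By the Arzel\`a--Ascoli theorem, the components converge uniformly along a subsequence to periodic orbits of $R_0$, possibly multiply covered. Uniformly close loops are homotopic, so the classes of these orbits add up to $\Gamma$.
\end{proof}

\subsection{Fibred cones, large groups, and infinitely many orbits}

\begin{proof}[Proof of Theorem \ref{thm:hom}]
By Proposition \ref{prop:3mfd}, there is a finite cover $p:Y'\to Y$ so that $p^*\phi$ lies in the closure of a fibred cone. Choose a fibration in this cone with connected fibre, and let $e$ be its Euler class. The fibre has genus at least two, since $Y'$ is irreducible and not a graph manifold. We have
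\[|p^*\phi(\PD(e))|=\|p^*\phi\|=\deg(p)\|\phi\|>0.\]
By Propositions \ref{prop:curves} and \ref{prop:orbits}, $\PD(e)$ is an integer combination of closed characteristics of $p^*\w$. So $p^*\phi$ is non-zero on one of them. That characteristic covers a closed characteristic $\gamma$ of $\w$ with $\phi(\gamma)\neq0$.

If the closed characteristics do not span $H_1(Y;\R)$, some non-zero integral class vanishes on all of them. By the above, this class has Thurston norm zero, so $Y$ is not hyperbolic.
\end{proof}

To pass from homology to multiplicity, we need covers whose homology is too big to be spanned by the lifts of finitely many loops. The following counting argument is familiar from the study of large groups; see \cite{Lac} for stronger statements.

\begin{lemma}\label{lem:large}
Let $G$ be a finitely generated large group and $g_1,\ldots,g_n\in G$. There are a finite index subgroup $G'\subset G$ and a non-zero homomorphism $G'\to\Z$ which vanishes on every element of $G'$ that is conjugate in $G$ to a power of some $g_i$.
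\end{lemma}

\begin{proof}
Choose a finite index normal subgroup $G_1\subset G$ and a surjection $\pi$ from $G_1$ to a free group $F$ of finite rank $r\geq2$. There are finitely many elements of $G_1$ so that any element of $G_1$ conjugate in $G$ to a power of some $g_i$ is conjugate in $G_1$ to a power of one of them. Let $w_1,\ldots,w_k$ be those of their images in $F$ which are non-trivial.

Free groups are residually finite and torsion-free. So there is a finite quotient $F\to A$ in which each $w_i$ has order $o_i>k$. Its kernel $F'$ is free of rank $1+|A|(r-1)>|A|$. An element of $F'$ which is conjugate in $F$ to a power of $w_i$ is conjugate in $F'$ to a power of one of $|A|/o_i$ fixed conjugates of $w_i^{o_i}$. All such elements therefore span a subspace of $H_1(F';\Q)$ of dimension at most $\sum_i|A|/o_i<|A|$. Choose a non-zero homomorphism $F'\to\Z$ vanishing on them, and pull it back to $G'=\pi^{-1}(F')$.
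\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:inf}]
Suppose there is no sequence $\gamma_1,\gamma_2,\ldots$ as in the statement. Taking a maximal finite sequence of this kind and adding a constant loop, we obtain the following property of $(Y,\w)$.
\begin{quote}
$(*)$ There is a finite set of loops so that every closed characteristic has a non-zero power which is freely homotopic to a power of one of these loops.
\end{quote}
This property passes to finite covers. So by Proposition \ref{prop:3mfd}, we may assume there is a degree one map $f:Y\to M$ to a closed hyperbolic 3-manifold. (If $Y$ is itself hyperbolic, take the identity.)

Apply Lemma \ref{lem:large} to $\pi_1(M)$ and the images under $f$ of the loops in $(*)$. We obtain a finite cover $M'\to M$ and a non-zero class $\psi\in H^1(M';\Z)$. Since $f$ is surjective on fundamental groups, the pullback $Y'\to Y$ of this cover is connected, and $f$ lifts to a degree one map $f':Y'\to M'$. Let $\phi=(f')^*\psi$. By $(*)$ and the choice of $\psi$, the class $\phi$ vanishes on a non-zero power of each closed characteristic of $Y'$, and hence on every closed characteristic of $Y'$.

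Theorem \ref{thm:hom} then implies $\|\phi\|=0$, so $\PD(\phi)$ is represented by spheres and tori. But $f'_*\PD(\phi)=\PD(\psi)\neq0$, and maps from spheres and tori to the hyperbolic manifold $M'$ are null-homologous. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:robust}]
Let $V$ be the vector field and write $\w=i_V(\beta\wedge d\beta)=d\beta+\sigma$. Then $\sigma$ is closed and $C^0$-small. Lift $\sigma$ to hyperbolic space, and let $\alpha_\sigma$ be the primitive obtained by integrating along geodesic rays from a base point. At distance $r$ from that point,
\[|\alpha_\sigma|\leq\|\sigma\|_{C^0}\int_0^r\frac{\sinh\rho}{\sinh r}\,d\rho\leq\|\sigma\|_{C^0}.\]
So $\alpha=\beta+\alpha_\sigma$ is a bounded primitive of $\w$, and $\alpha(V)\geq\frac12$ once $V$ is close enough to the Reeb vector field. Thus $\w$ is virtually contact, and Theorems \ref{thm:inf} and \ref{thm:hom} apply.
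\end{proof}

\begin{example}\label{ex:two}
We end with the two examples promised after Corollary \ref{cor:robust}.
\begin{enumerate}
\item Foulon--Hasselblatt \cite{FoH} construct contact forms $\beta$ with Anosov Reeb flow on closed hyperbolic 3-manifolds $Y$. Passing to a finite cover, assume $b_1(Y)>0$. Let $\w=d\beta+\sigma$, where $\sigma$ is closed, non-exact, and $C^1$-small. Its flow is Anosov and volume-preserving, hence transitive. If $\theta$ were a stabilizing form with $d\theta=h\w$, then $h$ would be invariant under the flow and so constant. As $\w$ is not exact, $h$ would vanish. The flow would then have a global cross-section, making $Y$ a torus bundle. So $\w$ is virtually contact but not stable.
\item Let $Y$ be the Heisenberg manifold, a circle bundle over $T^2$ with a connection form $\beta$ satisfying $d\beta=dx\wedge dy$. For any $\epsilon\neq0$, the characteristics of
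\[\w=dx\wedge dy+\epsilon\,\beta\wedge(dx+\sqrt2\,dy)\]
project to lines of irrational slope in $T^2$, so none of them is closed. Examples of this type are due to Zehnder \cite{Zeh} and Usher \cite{Ush}. They show that Corollary \ref{cor:robust} needs a topological hypothesis, even for the existence of one orbit.
\end{enumerate}
\end{example}

\end{document}
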